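\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Cb}{\overline{\mathcal{C}}}
\newcommand{\Omc}{\mathcal{O}}
\newcommand{\Smc}{\mathcal{S}}
\newcommand{\Vmc}{\mathcal{V}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{The Moving Slope of the Moduli Space of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

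\begin{abstract}
Let $s_g$ and $s'_g$ be the slopes of the effective and movable cones of the moduli space of stable curves of genus $g$. Chen, Farkas and Morrison asked whether these two sequences have the same lower limit. We prove that $s_g\le s'_g\le(1+\frac{12}{g-1})s_g$ for every $g\geq3$. More generally, for every fixed $c$, increasing $s_g$ by a factor $1+O(g^{-1/c})$ removes from the base locus all subvarieties of $\M_g$ of codimension at most $c$. Together with a theorem of Bakker and Grushevsky, this shows that the moving slope has order $(\log g)^{-2}$. We deduce that in large genus the subvarieties of $\M_g$ of bounded codimension are of general type in the sense of stacks, and that the locus swept out by pencils of stable curves has codimension tending to infinity.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Mb_g$ denote the moduli stack of stable complex curves of genus $g\geq3$. Its Picard group is generated by the Hodge class $\lambda$ and the boundary classes $\delta_0,\dots,\delta_{\lfloor g/2\rfloor}$, whose sum we denote by $\delta$. The \emph{slope} of an effective divisor of class $a\lambda-\sum b_i\delta_i$ is $a/\min b_i$ if all the $b_i$ are positive, and is $\infty$ otherwise. The \emph{effective slope} $s_g$ is the infimum of the slopes of all effective divisors. The \emph{moving slope} $s'_g$ is the same infimum taken over the \emph{movable} divisors, that is, those whose stable base locus has codimension at least two. In this article we show that the two are asymptotically equal, and that this remains true when two is replaced by any fixed codimension.

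We first recall what is known about $s_g$. The canonical class of $\Mb_g$ has slope $13/2$. Harris--Mumford \cite{HMu} and Eisenbud--Harris \cite{EH} proved that the moduli space is of general type for $g\geq24$ by finding divisors of slope $6+O(1/g)$. Harris and Morrison \cite{HMo} conjectured that $s_g\geq 6+12/(g+1)$, and Farkas and Popa \cite{FP} disproved this. The order of magnitude of $s_g$ was determined very recently.

\begin{thm}[Bakker--Grushevsky \cite{BG}]\label{thm: BG}
The product $s_g(\log g)^2$ stays between two positive constants as $g\to\infty$.
\end{thm}

A divisor of small slope gives information only about the curves that it does not contain, and such divisors can be rigid. For example, $s_3=9$ is the slope of the hyperelliptic divisor, while $s_3'=28/3$. As far as we know, the best upper bounds for the moving slope in large genus have been $s'_g<6+16/(g-1)$ for odd $g$, due to Farkas \cite{Far}, and $s'_g<6+18/(g+2)$ for even $g$, due to van der Geer and Kouvidakis \cite{GK}. Chen, Farkas and Morrison \cite[end of Section 1]{CFM} posed the following problem: is it true that
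\[\liminf_{g\to\infty}s_g=\liminf_{g\to\infty}s'_g\,?\]
Our first theorem answers this with an inequality that holds in each genus.

\begin{thm}\label{thm: moving}
For every $g\geq3$,
\[s_g\le s'_g\le\frac{g+11}{g-1+s_g}\,s_g.\]
In particular, $s'_g-s_g\le 36/(g-1)$, and $s'_g/s_g\to1$ as $g\to\infty$.
\end{thm}

For $c\geq0$, let $s_g^{(c)}$ be the infimum of the numbers $s$ for which the stable base locus of $s\lambda-\delta$ contains no subvariety of $\M_g$ of codimension at most $c$. Then $s^{(0)}_g=s_g$ and $s^{(1)}_g=s'_g$ (see Section \ref{sec: slopes}). Our main theorem is the following.

\begin{thm}\label{thm: main}
For every $c\geq1$ there is a constant $C$ so that for all large $g$,
\[s_g\le s_g^{(c)}\le\big(1+Cg^{-1/c}\big)s_g.\]
\end{thm}

Neither proof uses Theorem \ref{thm: BG}. Combined with it, they show that $s'_g$ and each $s_g^{(c)}$ have order $(\log g)^{-2}$, so there are movable divisors of arbitrarily small slope. Some restriction on $c$ is necessary: the hyperelliptic locus has codimension $g-2$ and is covered by complete curves on which $\delta/\lambda=8+4/g$. Our constants are not explicit, so we do not determine how fast $c$ may grow with $g$.

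Theorem \ref{thm: main} turns statements about the general curve into statements that hold outside a set of large codimension.

\begin{cor}\label{cor: applications}
Fix $c\geq1$. The following hold for all sufficiently large $g$.
\begin{enumerate}
\item Let $Y$ be a smooth projective variety carrying a family of stable curves of genus $g$, with smooth general member and generically finite moduli map. If $\dim Y\geq3g-3-c$, then $Y$ is of general type.
\item For each rational $\alpha\in[0,1]$, a sufficiently divisible multiple of $K_{\Mb_g}+\alpha\delta$ embeds the complement of a closed set of codimension greater than $c$ in the coarse space of $\M_g$.
\item There is a closed subset of $\M_g$ of codimension greater than $c$ that contains the smooth fibers of all non-isotrivial families of stable curves over smooth projective curves of genus $0$ or $1$.
\end{enumerate}
\end{cor}

Part (1) concerns the stack; we do not study the singularities of subvarieties of the coarse space.

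The main tool is differentiation along Schiffer variations. These generate a distribution of rank two on the universal curve. Differentiating the equation of a divisor along this distribution, and then taking a norm, changes the class of the divisor by only $(12\lambda-\delta)/(g-1)$. Thus we can afford $o(g)$ derivatives for each unit in the coefficient of $\lambda$. We show that this is enough by proving a multiplicity estimate, which may be of independent interest (see Theorem \ref{thm: mult}): a divisor of class $a\lambda-\sum b_i\delta_i$ has multiplicity $O(ag^{1-1/c})$ along every subvariety of $\M_g$ of codimension $c$. Its proof uses the integral stable cohomology of $\M_g$ \cite{Har,MW} and Faber's $\lambda_g\lambda_{g-1}$ pairing \cite{Fab}.

Lowering multiplicities by differentiation, and bounding them by intersecting the resulting divisors, are established techniques; see Demailly \cite{Dem} and Ein--K\"uchle--Lazarsfeld \cite{EKL}. The closest precedent for Theorem \ref{thm: moving} is the work of Grushevsky, Ibukiyama, Mondello and Salvati Manni \cite{GIMS}, who bounded the moving slope of $\mathcal A_g$ by differentiating Siegel modular forms. The commutators in Lemma \ref{lem: brackets} are a small part of the Virasoro action on the moduli of curves \cite{BS}.

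The paper is organized as follows. Section \ref{sec: prelim} fixes notation. In Section \ref{sec: schiffer} we construct the derivatives of a divisor and prove Theorem \ref{thm: moving}. Section \ref{sec: classes} bounds the cohomology class of a subvariety from below. We combine the two in Section \ref{sec: main} to prove Theorem \ref{thm: main}, and deduce Corollary \ref{cor: applications} in Section \ref{sec: applications}. The Appendix shows that subvarieties of small codimension are not homologous to zero.

\section{Slopes and base loci}\label{sec: prelim}

In this section we collect standard facts about $\Mb_g$ and define the slopes $s_g^{(c)}$.

\subsection{Divisors on the moduli space}
By a \emph{subvariety} we mean an integral closed substack. Multiplicities are computed in \'etale charts, and a class is ample if it is ample on the coarse space. Let $\pi:\Cb_g\to\Mb_g$ be the universal curve, let $\omega$ be its relative dualizing sheaf, let $\psi=c_1(\omega)$, and let $\Delta\subset\Mb_g$ be the boundary. We use the following facts, for which we refer to \cite{AC,ACG,Fuj,HMo2,HMu}.
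\begin{itemize}
\item $\operatorname{Pic}(\Mb_g)$ is freely generated over $\Z$ by $\lambda$ and the $\delta_i$.
\item The class $\kappa:=\pi_*(\psi^2)=12\lambda-\delta$ is ample, $\lambda$ is semiample, and the Hodge bundle is nef. The class $\psi$ is nef, as are the cotangent classes $\psi_i$ on $\Mb_{g,n}$.
\item The Kodaira--Spencer map identifies $\Omega^1_{\Mb_g}(\log\Delta)$ with $\pi_*(\omega^2)$. This bundle has first Chern class $13\lambda-\delta$.
\item Any two points of $\M_g$ lie on a complete irreducible curve in $\M_g$.
\end{itemize}
Since $\psi$ is nef and $\pi$-ample, $\psi+\epsilon\pi^*\kappa$ is ample for every $\epsilon>0$.

\begin{definition}
The \emph{weight} of a divisor on $\Mb_g$ is the coefficient of $\lambda$ in its class.
\end{definition}

\begin{lem}\label{lem: weight}
Let $D$ be an effective integral divisor of weight $a$. Then $a\geq0$, and every component of $D$ that meets $\M_g$ has multiplicity at most $a$.
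\end{lem}

\begin{proof}
Let $E$ be a prime divisor that meets $\M_g$. Take a complete irreducible curve in $\M_g$ through a point of $E$ and a point outside $E$. On this curve $E$ and $\lambda$ have positive degree, and the $\delta_i$ have degree zero. Hence the weight of $E$ is a positive integer. The boundary divisors have weight zero, and the lemma follows.
\end{proof}

\subsection{The slopes $s_g^{(c)}$}\label{sec: slopes}
For a class $L\in\operatorname{Pic}(\Mb_g)\otimes\Q$, let $\B(L)$ be the closed set of points \emph{of $\M_g$} that lie on every effective $\Q$-divisor of class $L$.

\begin{definition}
For $c\geq0$, let $s^{(c)}_g:=\inf\{s\in\Q:\operatorname{codim}\B(s\lambda-\delta)>c\}$.
\end{definition}

As $\lambda$ is semiample, $\B(s\lambda-\delta)$ has codimension greater than $c$ for every rational $s>s_g^{(c)}$.

\begin{lem}\label{lem: slopes}
We have $s_g^{(0)}=s_g$ and $s_g^{(1)}=s'_g$.
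\end{lem}

\begin{proof}
If $D$ is effective of finite slope $s$, then $s\lambda-\delta$ is the sum of a positive multiple of $D$ and an effective boundary divisor. This gives $s_g^{(0)}\le s_g$ and $s_g^{(1)}\le s'_g$. It is clear that $s_g\le s_g^{(0)}$. Finally, suppose that $\B(s\lambda-\delta)$ has codimension at least two. For sufficiently divisible $k$, the fixed part of $|k(s\lambda-\delta)|$ is supported on $\Delta$. Removing it leaves a movable divisor of slope at most $s$.
\end{proof}

\section{Differentiating along Schiffer variations}\label{sec: schiffer}

We now deform a given divisor at a small cost in its class. The derivatives are taken on $\Cb_g$, and we record them as ideal sheaves.

\subsection{Nef sheaves}

\begin{definition}
A coherent sheaf $\Smc$ on $\Cb_g$ is \emph{nef} if for every morphism $u:T\to\Cb_g$ from a smooth projective curve, every line bundle on $T$ that receives a non-zero map from $u^*\Smc$ has non-negative degree.
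\end{definition}

A quotient of a nef sheaf is nef, and so is the tensor product of a nef sheaf with a nef line bundle. If $\Smc'\to\Smc\to\Smc''\to0$ is exact and $\Smc'$, $\Smc''$ are nef, then $\Smc$ is nef. Indeed, a non-zero map from $u^*\Smc$ is either non-zero on $u^*\Smc'$ or factors through $u^*\Smc''$.

\begin{lem}\label{lem: sections}
Let $I\subset\Omc_{\Cb_g}$ be a non-zero ideal and let $L$ be a line bundle so that $I\otimes L$ is nef. Let $H$ be an ample $\Q$-divisor class, and let $F$ be a finite set of points outside the zero locus of $I$. Then there is an effective $\Q$-divisor $G$ of class $L+H$ that avoids $F$ and satisfies $\mult_WG\geq\ord_WI$ for every subvariety $W\subset\Cb_g$.
\end{lem}

\begin{proof}
Let $\beta$ be the blow-up of $I$, and let $\Omc(-E)$ be the inverse image ideal. The line bundle $\beta^*L(-E)$ is a quotient of $\beta^*(I\otimes L)$, so it is nef. For small rational $\eta>0$, the class $\beta^*H-\eta E$ is ample. Hence $\beta^*(L+H)-(1+\eta)E$ is ample, and is represented by an effective $\Q$-divisor that avoids $\beta^{-1}(F)$. Adding $(1+\eta)E$ gives an effective $\Q$-divisor of class $\beta^*(L+H)$. Since $\Cb_g$ is normal, this divisor is $\beta^*G$ for an effective $G$ of class $L+H$. It avoids $F$, and the bound on multiplicities follows by applying the valuation $\ord_W$ to the inequality $\beta^*G\geq E$.
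\end{proof}

\subsection{The derivatives of a divisor}
Near a node, $\pi$ has the form $t=xy$. It follows that there is an exact sequence of vector bundles
\[0\to\omega^{-1}\to T_{\Cb_g}(-\log\pi^{-1}\Delta)\to\pi^*T_{\Mb_g}(-\log\Delta)\to0.\]
The dual of the evaluation map $\pi^*\pi_*(\omega^2)\to\omega^2$ is a map $\omega^{-2}\to\pi^*T_{\Mb_g}(-\log\Delta)$. Its value at a pointed smooth curve $(X,p)$ is the Schiffer variation of $X$ at $p$. Pulling back the sequence above along this map gives an extension
\begin{equation}\label{eqn: V}
0\to\omega^{-1}\to\Vmc\to\omega^{-2}\to0,
\end{equation}
together with a map $\Vmc\to T_{\Cb_g}$. Thus local sections of $\Vmc$ act on functions as derivations.

\begin{definition}
Let $D$ be an effective integral divisor on $\Mb_g$. Let $I_0$ be the ideal of $\pi^*D$, and let $I_{N+1}$ be the ideal generated by $I_N$ and the functions $v(h)$, where $v$ and $h$ are local sections of $\Vmc$ and $I_N$. Define $B_N(D)\subset\M_g$ to be the set of curves $X$ so that $I_N$ vanishes on the whole fiber $\pi^{-1}(X)$.
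\end{definition}

The set $B_N(D)$ is contained in $D$, and it is closed because $\pi$ is open. The next two lemmas give the cost of a derivative and the number of derivatives that we need.

\begin{lem}\label{lem: nef}
For every $N\geq0$, the sheaf $I_N\otimes\Omc(\pi^*D)\otimes\omega^{2N}$ is nef.
\end{lem}

\begin{proof}
Write $L_N=\Omc(\pi^*D)\otimes\omega^{2N}$. The sheaf $I_0\otimes L_0$ is trivial. Suppose that $I_N\otimes L_N$ is nef. By the Leibniz rule, $v\otimes h\mapsto v(h)$ defines an $\Omc$-linear surjection $\Vmc\otimes I_N\to I_{N+1}/I_N$. So $(I_{N+1}/I_N)\otimes L_{N+1}$ is a quotient of
\[(\Vmc\otimes\omega^2)\otimes(I_N\otimes L_N).\]
This sheaf is nef, because \eqref{eqn: V} makes $\Vmc\otimes\omega^2$ an extension of $\Omc$ by the nef line bundle $\omega$. The subsheaf $I_N\otimes L_{N+1}=I_N\otimes L_N\otimes\omega^2$ is also nef. Hence $I_{N+1}\otimes L_{N+1}$ is nef.
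\end{proof}

\begin{lem}\label{lem: brackets}
Let $Z\subset\M_g$ be a subvariety of codimension $c\geq1$. If $N\geq c\cdot\mult_ZD$, then $Z$ is not contained in $B_N(D)$.
\end{lem}

\begin{proof}
Let $m=\mult_ZD$, and let $X$ be a general point of $Z$. Choose coordinates $x_1,\dots,x_{3g-3}$ centered at $X$ on its deformation space, so that $Z=\{x_1=\dots=x_c=0\}$. A local equation $f$ of $D$ lies in $(x_1,\dots,x_c)^m$. Its $m$-th differential at $X$ is a non-zero symmetric form on the normal space of $Z$.

Let $z$ be a local coordinate along the fibers of $\pi$, and let $q_i(x,z)\,dz^2$ be the quadratic differential that corresponds to $dx_i$. The image of $\Vmc$ in $T_{\Cb_g}$ is spanned by
\[\xi=\partial_z\quad\text{and}\quad\eta_0=\sum_iq_i\,\partial_{x_i}.\]
Define $\eta_j:=[\xi,\eta_{j-1}]=\sum_i(\partial_z^jq_i)\,\partial_{x_i}$. The functions $q_1(0,z),\dots,q_c(0,z)$ are linearly independent, so their Wronskian is non-zero at a general point $p\in X$. This says that $\eta_0,\dots,\eta_{c-1}$ span the normal space of $Z$ at $(X,p)$.

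The value of $\eta_{j_1}\cdots\eta_{j_m}f$ at $(X,p)$ is the $m$-th differential of $f$ evaluated on $\eta_{j_1},\dots,\eta_{j_m}$. It is therefore non-zero for some $j_1,\dots,j_m\le c-1$. Each $\eta_j$ is a linear combination of words of length $j+1$ in $\xi$ and $\eta_0$, so this function lies in $I_{cm}\subset I_N$. Thus $X\notin B_N(D)$.
\end{proof}

\subsection{Returning to $\Mb_g$}
The next step divides the cost of each derivative by $2g-2$.

\begin{prop}\label{prop: descent}
Let $D$ be an effective integral divisor, let $N\geq0$ be an integer, and let $t>N/(g-1)$ be rational. Let $F\subset\M_g\setminus B_N(D)$ be a finite set, and let $Z\subsetneq\M_g$ be a subvariety. Then there is an effective $\Q$-divisor $D'$ of class $D+t\kappa$ that avoids $F$ and satisfies
\[\mult_ZD'\geq\mult_ZD-N.\]
In particular, $\B(D+t\kappa)\subset B_N(D)$.
\end{prop}

\begin{proof}
Let $\epsilon>0$ be rational. By Lemmas \ref{lem: sections} and \ref{lem: nef}, there is an effective $\Q$-divisor $G$ on $\Cb_g$ of class
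\[\pi^*(D+\epsilon\kappa)+(2N+\epsilon)\psi\]
that contains no fiber over $F$, and whose multiplicity along $\pi^{-1}(Z)$ is at least the order of $I_N$. A derivation lowers orders by at most one, so this multiplicity is at least $\mult_ZD-N$.

The class $(\psi+\epsilon\pi^*\kappa)/(2g-2)$ is ample and has degree one on the fibers. Represent it by an effective $\Q$-divisor $A$ that avoids the finite set $G\cap\pi^{-1}(F)$, and contains neither $\pi^{-1}(Z)$ nor a component of $G$. Then $D'':=\pi_*(G\cdot A)$ is effective and avoids $F$. Its class is
\[D+\Big(\epsilon+\frac{2N+\epsilon}{2g-2}+\epsilon(2N+\epsilon)\Big)\kappa.\]

We claim that $\mult_ZD''\geq\mult_{\pi^{-1}(Z)}G$. Choose integers $k,e>0$ so that $kG$ and $eA$ are integral, and let $\mu=\mult_{\pi^{-1}(Z)}(kG)$. Near a general point of $Z$, the divisor $eA$ is finite and flat of degree $e$ over the base, and $keD''$ is cut out by the norm of a local equation $h$ of $kG$. Both $Z$ and $\pi$ are smooth there, so $h\in I_Z^\mu\,\Omc_{eA}$, where $I_Z$ is the ideal of $Z$. Multiplication by $h$ is then an $e\times e$ matrix with entries in $I_Z^\mu$. Its determinant lies in $I_Z^{e\mu}$, which proves the claim.

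If $\epsilon$ is small, the coefficient of $\kappa$ above is less than $t$. To obtain $D'$, add to $D''$ an effective $\Q$-divisor that avoids $F$ and represents the remaining multiple of the ample class $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: moving}]
Let $s>s_g$ be rational, and let $D$ be an effective integral divisor of class $k(s\lambda-\delta)$ with $k>0$. Its weight is $a=ks$. By Lemmas \ref{lem: weight} and \ref{lem: brackets}, the set $B_a(D)$ contains no divisor. Proposition \ref{prop: descent} then shows that $\B(D+t\kappa)$ has codimension at least two for every rational $t>a/(g-1)$. Since
\begin{equation}\label{eqn: class}
D+t\kappa=(ks+12t)\lambda-(k+t)\delta,
\end{equation}
Lemma \ref{lem: slopes} gives $s_g'\le(ks+12t)/(k+t)$. Letting $t\to ks/(g-1)$ and $s\to s_g$ proves the upper bound. It implies that $s'_g-s_g\le s_g(12-s_g)/(g-1+s_g)\le36/(g-1)$. The lower bound holds by definition.
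\end{proof}

\section{Cohomology classes of subvarieties}\label{sec: classes}

To go beyond divisors, we need a substitute for Lemma \ref{lem: weight}. It is provided by the following theorem, whose proof occupies this section. From now on $c\geq1$ is fixed, and all implied constants depend only on $c$.

\begin{thm}\label{thm: degree}
There is a constant $A_c$ so that the following holds for all large $g$. Let $Z\subset\M_g$ be a subvariety of codimension $c$, and suppose that
\[\lambda^c=x[Z]+[Z']\quad\text{in }H^{2c}(\M_g;\Q),\]
where $x\geq0$ and $Z'$ is an effective $\Q$-cycle. Then $x\le A_c\,g^{c-1}$.
\end{thm}

\subsection{Integrality}
Let $\kappa_d=\pi_*(\psi^{d+1})$. For a partition $\mu=(d_1,\dots,d_\ell)$ of $c$, write $\kappa_\mu=\kappa_{d_1}\cdots\kappa_{d_\ell}$ and $\ell(\mu)=\ell$. The following is due to Harer \cite{Har} and Madsen--Weiss \cite{MW}.

\begin{thm}\label{thm: stable}
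For large $g$, the cohomology groups $H^{2c}(\M_g;\Z)$ of the stacks $\M_g$ are isomorphic to a single finitely generated group, compatibly with the classes $\kappa_\mu$. These classes form a basis of $H^{2c}(\M_g;\Q)$.
\end{thm}

We also need to know that the class of a subvariety does not vanish. The proof is in the Appendix.

\begin{thm}\label{thm: nonzero}
If $Z\subset\M_g$ is a subvariety of codimension $c<g-2$, then $[Z]\neq0$ in $H^{2c}(\M_g;\Q)$.
\end{thm}

The class of a subvariety of a smooth stack is integral. Hence there is an integer $e_c>0$, independent of $g$ and $Z$, so that for large $g$,
\begin{equation}\label{eqn: lattice}
[Z]=\sum_\mu p_\mu\kappa_\mu,\qquad\text{where the }e_cp_\mu\text{ are integers, not all zero.}
\end{equation}

\subsection{The $\lambda_g\lambda_{g-1}$ pairing}
Let $\lambda_i$ be the Chern classes of the Hodge bundle. The class $\lambda_g\lambda_{g-1}$ pulls back to zero on the normalization of $\Delta$ \cite{Fab}. On the other hand, the kernel of $H^*(\Mb_g;\Q)\to H^*(\M_g;\Q)$ consists of classes pushed forward from this normalization \cite[Corollaire 8.2.8]{Del}. Therefore, for $\alpha,\beta\in H^*(\Mb_g;\Q)$, the number
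\begin{equation}\label{eqn: pairing}
\int_{\Mb_g}\alpha\,\beta\,\lambda_g\lambda_{g-1}
\end{equation}
depends on $\alpha$ only through its restriction to $\M_g$.

For a tuple $\kk=(k_1,\dots,k_n)$ of positive integers, let $\langle\kk\rangle$ be the push-forward of $\psi_1^{k_1}\cdots\psi_n^{k_n}$ from $\Mb_{g,n}$ to $\Mb_g$. This class has codimension $|\kk|:=\sum(k_i-1)$. Set
\[w(\kk):=\frac{(2g-3+n)!}{\prod_i(2k_i-1)!!}.\]
The next formula was conjectured by Faber \cite{Fab}. Getzler and Pandharipande \cite{GP} derived it from the Virasoro constraints, and a direct proof is given in \cite{LX}.

\begin{thm}\label{thm: faber}
There is a number $\gamma_g>0$ so that $\int_{\Mb_g}\langle\kk\rangle\lambda_g\lambda_{g-1}=\gamma_g\,w(\kk)$ whenever $|\kk|=g-2$.
\end{thm}

\begin{definition}
Let $g$ be large and $|\kk|=g-2-c$. Define $\phi_\kk:H^{2c}(\M_g;\Q)\to\Q$ by
\[\phi_\kk(\alpha):=\frac1{\gamma_g\,w(\kk)}\int_{\Mb_g}\overline\alpha\,\langle\kk\rangle\,\lambda_g\lambda_{g-1},\]
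where $\overline\alpha$ is any extension of $\alpha$ to $\Mb_g$. An extension exists by Theorem \ref{thm: stable}.
\end{definition}

\begin{lem}\label{lem: positive}
The functional $\phi_\kk$ is non-negative on the classes of effective cycles.
\end{lem}

\begin{proof}
Up to a positive factor, $\phi_\kk([Z])$ is the degree of $\lambda_g\lambda_{g-1}\prod\psi_i^{k_i}$ on the flat pull-back of $\overline Z$ to $\Mb_{g,n}$. The $\psi_i$ are limits of ample classes. It thus suffices to know that $\lambda_g\lambda_{g-1}$ has non-negative degree on every subvariety of dimension $2g-1$. This holds for any product of Chern classes of a nef bundle, by the theorem of Fulton and Lazarsfeld \cite{FL}; see also \cite[Section 8.3]{Laz}.
\end{proof}

We now evaluate $\phi_\kk$ to leading order. For $d,k\geq1$, let
\[r_d(k):=\frac1{(2k+1)(2k+3)\cdots(2k+2d-1)},\]
and let
\[M_d(\kk):=(2g-2+n)\,r_d(1)-\sum_{i=1}^nr_d(k_i).\]

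\begin{lem}\label{lem: asymptotics}
If $|\kk|=g-2-c$ and $n\le2g$, then for every partition $\mu=(d_1,\dots,d_\ell)$ of $c$,
\[\phi_\kk(\kappa_\mu)=M_{d_1}(\kk)\cdots M_{d_\ell}(\kk)+O(g^{\ell-1}).\]
\end{lem}

\begin{proof}
Let $\rho$ be the map that forgets the $j$-th point of $\Mb_{g,j}$. The standard relations $\kappa_d=\rho^*\kappa_d+\psi_j^d$ and $\psi_j\psi_i=\psi_j\,\rho^*\psi_i$ (see \cite[Chapter XVII]{ACG}) show that on $\Mb_{g,n}$, the pull-back of $\kappa_d$ from $\Mb_g$ agrees with $\kappa_d-\sum_i\psi_i^d$ after multiplication by $\psi_1\cdots\psi_n$. Hence
\begin{equation}\label{eqn: recursion}
\kappa_d\,\langle\kk\rangle=\langle k_1,\dots,k_n,d+1\rangle-\sum_{i=1}^n\langle k_1,\dots,k_i+d,\dots,k_n\rangle.
\end{equation}
Give each term $\pm\langle\kk'\rangle$ on the right the factor $\pm w(\kk')/w(\kk)$. These factors are $(2g-2+n)r_d(1)$ and the numbers $-r_d(k_i)$. Their sum is $M_d(\kk)$, and the sum of their absolute values is $O(g)$.

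Apply \eqref{eqn: recursion} for $d=d_1,\dots,d_\ell$ in turn. Let $S_j$ be the sum, over all terms obtained after $j$ steps, of the product of their $j$ factors. Then $S_0=1$, and $S_\ell=\phi_\kk(\kappa_\mu)$ by Theorem \ref{thm: faber}. Any tuple $\kk'$ that occurs is obtained from $\kk$ by changing or appending at most $c$ entries, so $M_d(\kk')=M_d(\kk)+O(1)$. It follows that $S_j=M_{d_j}(\kk)S_{j-1}+O(g^{j-1})$, which proves the lemma.
\end{proof}

\subsection{Choosing the functionals}

\begin{proof}[Proof of Theorem \ref{thm: degree}]
Let $U=\{\nu\in\R_{>0}^c:\sum_jj\nu_j<1\}$. For $\nu\in U$ and large $g$, let $\kk(\nu)$ have $\lfloor\nu_jg\rfloor$ entries equal to $j+1$ for each $j=1,\dots,c$, and one further entry chosen so that $|\kk(\nu)|=g-2-c$. Then $M_d(\kk(\nu))=g\,m_d(\nu)+O(1)$, where
\[m_d(\nu):=2r_d(1)+\sum_{j=1}^c\nu_j\big(r_d(1)-r_d(j+1)\big).\]

The affine map $m=(m_1,\dots,m_c):\R^c\to\R^c$ is invertible. If it were not, some non-trivial combination $R(k)=\sum_{d=1}^cy_dr_d(k)$ would take the same value at $k=1,\dots,c+1$. The rational function $R(k)-R(1)$ has a numerator of degree at most $c$, so $R$ would be constant. But $R$ has a pole at $k=\frac12-d$, where $d$ is the largest index with $y_d\neq0$.

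Thus $m(U)$ is open, and the monomials $m_\mu=m_{d_1}\cdots m_{d_\ell}$, for $\mu$ a partition of $c$, are linearly independent functions on $U$. Fix a finite set $U_0\subset U$, depending only on $c$, on which they remain independent. By \eqref{eqn: lattice} and Lemma \ref{lem: asymptotics},
\[\phi_{\kk(\nu)}([Z])=\sum_\mu p_\mu\,g^{\ell(\mu)}\big(m_\mu(\nu)+O(1/g)\big)\qquad\text{for }\nu\in U_0.\]
The matrix $(m_\mu(\nu))$ is injective. So there is a constant $\epsilon_c>0$ with the property that for large $g$,
\[\max_{\nu\in U_0}\big|\phi_{\kk(\nu)}([Z])\big|\geq\epsilon_c\max_\mu|p_\mu|\,g^{\ell(\mu)}\geq\frac{\epsilon_c}{e_c}\,g.\]
On the other hand, $\lambda=\kappa_1/12$ on $\M_g$. Lemmas \ref{lem: positive} and \ref{lem: asymptotics} give
\[0\le x\,\phi_{\kk(\nu)}([Z])\le\phi_{\kk(\nu)}(\lambda^c)=O(g^c)\qquad\text{for }\nu\in U_0.\]
Comparing the last two displays shows that $x=O(g^{c-1})$.
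\end{proof}

\section{Base loci of large codimension}\label{sec: main}

By Lemma \ref{lem: brackets} and Proposition \ref{prop: descent}, Theorem \ref{thm: main} reduces to the following multiplicity estimate.

\begin{thm}\label{thm: mult}
For every $c\geq1$ there is a constant $C_c\geq1$ so that the following holds for all large $g$. If $D$ is an effective integral divisor of weight $a$ on $\Mb_g$, and $Z\subsetneq\M_g$ is a subvariety of codimension at most $c$, then
\[\mult_ZD\le C_c\,a\,g^{1-1/c}.\]
\end{thm}

\begin{proof}
If $a=0$, then $D$ does not meet $\M_g$ by Lemma \ref{lem: weight}. So assume that $a\geq1$. We use induction on $c$, the case $c=1$ being Lemma \ref{lem: weight}. Let $c\geq2$ and set
\[N:=\big\lceil(c-1)\,C_{c-1}\,a\,g^{1-1/(c-1)}\big\rceil.\]
By the inductive hypothesis and Lemma \ref{lem: brackets}, $B_N(D)$ has codimension at least $c$. If $g$ is large in terms of $c$, then $N/(g-1)<a$, so Proposition \ref{prop: descent} applies with $t=a$.

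It suffices to treat a subvariety $Z$ of codimension exactly $c$ for which $m:=\mult_ZD$ exceeds $N$. We choose effective $\Q$-divisors $D_1,\dots,D_c$ of class $D+a\kappa$, each of multiplicity at least $m-N$ along $Z$, that intersect properly in $\M_g$. Suppose that $D_1,\dots,D_{j-1}$ have been chosen, where $j\le c$. Each component of $\M_g\cap D_1\cap\dots\cap D_{j-1}$ has codimension $j-1<c$, and so contains a point outside $B_N(D)$. Proposition \ref{prop: descent} provides a divisor $D_j$ that avoids one such point on each component.

On $\M_g$, the product $D_1\cdots D_c$ is an effective cycle of class $(13a\lambda)^c$, and $Z$ is one of its components. The coefficient of $Z$ is at least $\prod_j\mult_ZD_j\geq(m-N)^c$. This is \cite[Corollary 12.4]{Ful}, applied on a transversal to $Z$ at a general point. Theorem \ref{thm: degree} now gives
\[\Big(\frac{m-N}{13a}\Big)^c\le A_c\,g^{c-1}.\]
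Hence $m\le N+13A_c^{1/c}a\,g^{1-1/c}$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
The lower bound is clear. Let $s>s_g$ be rational, and let $D$ be an effective integral divisor of class $k(s\lambda-\delta)$ with $k>0$. Its weight $a=ks$ is a positive integer. Set $N=\lceil c\,C_c\,a\,g^{1-1/c}\rceil$. By Theorem \ref{thm: mult} and Lemma \ref{lem: brackets}, $B_N(D)$ has codimension greater than $c$. By Proposition \ref{prop: descent}, so does $\B(D+t\kappa)$ for every rational $t>N/(g-1)$. It follows from \eqref{eqn: class} that
\[s_g^{(c)}\le s\Big(1+\frac{12N}{a(g-1)}\Big)\le s\big(1+Cg^{-1/c}\big),\]
where $C$ depends only on $c$. Now let $s\to s_g$.
\end{proof}

\section{Applications to families of stable curves}\label{sec: applications}

Here we prove Corollary \ref{cor: applications}. For its first two parts we need only the classical bound $s_g\le6+O(1/g)$ of \cite{HMu,EH}. With Theorem \ref{thm: main}, it shows that
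\[B:=\B\big(\tfrac{25}4\lambda-\delta\big)\]
has codimension greater than $c$ for large $g$. Note also that
\begin{equation}\label{eqn: canonical}
K_{\Mb_g}=13\lambda-2\delta=\tfrac{44}{23}\big(\tfrac{25}4\lambda-\delta\big)+\tfrac2{23}\kappa.
\end{equation}

\begin{proof}[Proof of (1) of Corollary \ref{cor: applications}]
Let $f:\mathcal X\to Y$ be the family. We use the same symbols for classes on $\Mb_g$ and for their pull-backs to $Y$. After blowing up, we may assume that the singular fibers lie over a reduced normal crossings divisor $\Gamma$. Then $\delta-\Gamma$ is effective. Pulling back logarithmic forms gives a generically surjective map
\[f_*(\omega_f^2)\to\Omega^1_Y(\log\Gamma),\]
whose kernel $\mathcal N$ has rank $r\le c$. Taking determinants shows that the class $K_Y+\Gamma-(13\lambda-\delta)+c_1(\mathcal N)$ is effective.

Let $h=r(r+3)/2$. The Wronskian along the fibers of a local basis of $\mathcal N$ defines a non-zero map $f^*\det\mathcal N\to\omega_f^h$ wherever $f$ is smooth and $\mathcal N$ is locally free. The complement of this locus has codimension at least two in the normal variety $\mathcal X$. So $h\,c_1(\omega_f)-f^*c_1(\mathcal N)$ is effective. Multiplying by the nef class $c_1(\omega_f)$ and pushing forward, we find that $h\kappa-(2g-2)c_1(\mathcal N)$ is pseudo-effective. With \eqref{eqn: canonical}, it follows that
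\[K_Y-\tfrac{44}{23}\big(\tfrac{25}4\lambda-\delta\big)-\Big(\frac2{23}-\frac h{2g-2}\Big)\kappa\]
is pseudo-effective. The class $\frac{25}4\lambda-\delta$ is effective on $Y$, because the general member of the family lies outside $B$. The class $\kappa$ is big on $Y$, and $\frac2{23}-\frac h{2g-2}>0$ for large $g$. Hence $K_Y$ is big.
\end{proof}

\begin{proof}[Proof of (2) of Corollary \ref{cor: applications}]
By \eqref{eqn: canonical}, a sufficiently divisible multiple of $K_{\Mb_g}+\alpha\delta$ is the sum of a very ample divisor on the coarse space and a divisor with no base points in $\M_g\setminus B$. It therefore embeds the coarse space of $\M_g\setminus B$.
\end{proof}

\begin{proof}[Proof of (3) of Corollary \ref{cor: applications}]
By Theorems \ref{thm: BG} and \ref{thm: main}, $\B(2\lambda-\delta)$ has codimension greater than $c$ for large $g$. Consider a family of stable curves over a smooth projective curve of genus $b\le1$, with a smooth fiber outside this set. Write $\lambda,\delta,\kappa$ for the degrees of these classes on the base. Then $0\le\delta\le2\lambda$.

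The minimal resolution $S$ of the total space satisfies
\[K_S^2=\kappa+8(g-1)(b-1)\quad\text{and}\quad c_2(S)=\delta+4(g-1)(b-1).\]
If $S$ has non-negative Kodaira dimension, then $K_S^2\le3c_2(S)$ by the Bogomolov--Miyaoka--Yau inequality \cite{BHPV}. Otherwise $S$ is a blow-up of a geometrically ruled surface, and $K_S^2\le2c_2(S)$. In both cases $\kappa\le3\delta$. Thus $12\lambda\le4\delta\le8\lambda$, so $\lambda=\delta=\kappa=0$. Since $\kappa$ is ample, the family is isotrivial.
\end{proof}

\appendix

\section{The Proof of Theorem \ref{thm: nonzero}}

Let $Z\subset\M_g$ be a subvariety of codimension $c<g-2$. Since the pairing \eqref{eqn: pairing} depends only on the restriction of $\alpha$ to $\M_g$, Theorem \ref{thm: nonzero} follows from the next proposition.

\begin{prop}\label{prop: positive}
We have $\int_{\overline Z}\lambda_g\lambda_{g-1}\kappa^{g-2-c}>0$.
\end{prop}

We prove this by integrating Chern forms. Strict positivity comes from the pencils that appear in the classical proof of Noether's theorem.

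\begin{lem}\label{lem: pencil}
Let $X$ be a smooth non-hyperelliptic curve of genus $g$, with canonical bundle $K$. Let $\theta_1,\dots,\theta_g$ be a basis of $H^0(K)$, and let $N\subset H^0(K^2)$ be a subspace of dimension at most $g-2$. Then there are $v,v'\in H^0(K)$ and an index $j$ so that the $2g-1$ products $v\theta_i$ (for all $i$) and $v'\theta_i$ (for $i\neq j$) are linearly independent modulo $N$.
\end{lem}

\begin{proof}
Let $P$ be a sum of $g-2$ general points of $X$. Then $N\cap H^0(K^2(-P))=0$ and $h^0(\Omc(P))=1$. By the general position theorem, $|K(-P)|$ is a pencil without base points \cite[Chapter III]{ACGH}. Let $v,v'$ be a basis of $H^0(K(-P))$. By the base-point-free pencil trick, the kernel of
\[H^0(K(-P))\otimes H^0(K)\to H^0(K^2(-P))\]
is isomorphic to $H^0(\Omc(P))$, so it is spanned by $v\otimes v'-v'\otimes v$. It remains to choose $j$ so that $\theta_j$ occurs in $v$ with non-zero coefficient.
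\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: positive}]
Choose a smooth projective variety $Y$ and a generically finite surjection $Y\to\overline Z$, so that the singular curves lie over a normal crossings divisor with complement $Y^\circ$. Pulling back a Fubini--Study form, we represent $\kappa$ on $Y$ by a smooth semipositive form $\chi$ that is positive at a general point. Let $c_r$ be the Chern forms of the Hodge metric over $Y^\circ$. Polynomials in these forms are integrable, and as currents they represent the corresponding polynomials in the classes $\lambda_r$ on $Y$; see \cite{Mum}, \cite[Section 5]{CKS} and \cite[Section 5]{Kol}. It is therefore enough to show that $c_g\wedge c_{g-1}\wedge\chi^{g-2-c}$ is non-negative on $Y^\circ$ and positive somewhere.

Fix a point of $Y^\circ$ with fiber $X$, and let $\theta_1,\dots,\theta_g$ be an orthonormal basis of $H^0(K)$. A quadratic differential $q$ on $X$ is a cotangent vector to $\M_g$, and we write $[q]$ for its pull-back to $Y$. The codifferential of the period map is the multiplication of abelian differentials. So, by Griffiths' curvature formula, the curvature matrix of the Hodge bundle at this point is, up to a positive constant and transposition,
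\[\Theta_{ij}=\sum_k[\theta_i\theta_k]\wedge\overline{[\theta_j\theta_k]}.\]

Let $v=\sum v_k\theta_k$, where the $v_k$ are independent standard complex Gaussian variables. For $S\subset\{1,\dots,g\}$, put
\[\Phi_S(v):=\bigwedge_{i\in S}\sqrt{-1}\,[v\theta_i]\wedge\overline{[v\theta_i]}.\]
By Wick's formula, the expectation of $\Phi_S(v)$ is a sum over the permutations $\sigma$ of $S$, in which $[v\theta_i]$ is paired with $\overline{[v\theta_{\sigma(i)}]}$. Reordering these one-forms contributes the sign of $\sigma$. The expectation is thus the principal minor $\det(\sqrt{-1}\,\Theta_{ij})_{i,j\in S}$. Consequently $c_g\wedge c_{g-1}\wedge\chi^{g-2-c}$ is a positive multiple of the expectation, over independent $v$ and $v'$, of
\[\sum_{j=1}^g\Phi_{\{1,\dots,g\}}(v)\wedge\Phi_{\{1,\dots,g\}\setminus\{j\}}(v')\wedge\chi^{g-2-c}.\]
Each term is a product of semipositive $(1,1)$-forms, and so is non-negative.

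At a general point of $Y^\circ$, the form $\chi$ is positive and the cotangent space of $Y$ is $H^0(K^2)/N$, where $N$ is the conormal space of $Z$. The curve $X$ is not hyperelliptic, because $c<g-2$. Lemma \ref{lem: pencil} then gives $v$, $v'$ and $j$ for which the $2g-1$ covectors in the $j$-th term are independent. That term is positive for an open set of pairs $(v,v')$, so the expectation is positive.
\end{proof}

\end{document}
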